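\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\lsm}{\lesssim}
\newcommand{\La}{\Lambda}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\jb}[1]{\langle#1\rangle}

\begin{document}
\title[Large dispersive water waves]{Global stability of dispersive solutions of arbitrary size for two dimensional gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76B15, 35B40, 35B35}
\keywords{Water waves, modified scattering, large data, nonlinear stability, linearized equation}

\begin{abstract}
We prove that modified scattering is an open property for two dimensional gravity waves in deep water, whatever the size of the solution. If a smooth localized solution has modified linear asymptotics, then all nearby data generate global solutions with asymptotics of the same kind. We also give a necessary and sufficient condition for this behavior that involves a single time. It yields explicit open sets of forward global solutions whose scale-invariant size is arbitrarily large. Earlier global results for the localized Cauchy problem require small data.

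The proof shows that the linearized flow around a large dispersing wave grows more slowly than any power of time. At moderate frequencies we adapt the nilpotent mechanism used by Shen and Wu for the Schr\"odinger final-state problem. The derivatives lost in this step are recovered from the almost conservation of wave action.
\end{abstract}
\maketitle

\section{Introduction}

We study the irrotational gravity water wave system in infinite depth,
\begin{equation}\label{ww}
h_t=G(h)\psi,\qquad
\psi_t=-h-\frac12\psi_x^2+\frac{(G(h)\psi+h_x\psi_x)^2}{2(1+h_x^2)},\qquad x\in\R .
\end{equation}
Here $h$ is the elevation, $\psi$ is the trace of the velocity potential, and $G(h)$ is the Dirichlet--Neumann operator. Put
\[
\La:=|D|^{1/2},\qquad U:=h+i\La\psi,\qquad S:=t\partial_t+2x\partial_x .
\]
The system is invariant under $U\mapsto\lambda^{-2}U(\lambda t,\lambda^2x)$. Our data lie in
\[
\Sigma:=\{f:\ f,\ x\partial_xf\in H^\infty(\R)\},\qquad
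\|f\|_{\Sigma_n}:=\|f\|_{H^n}+\|x\partial_xf\|_{H^n}.
\]

Local well-posedness for data of any size goes back to Wu~\cite{Wu97}; see also \cite{La,ABZ}. For small localized data, Wu~\cite{Wu09} proved almost global existence. Ionescu and Pusateri~\cite{IP} and Alazard and Delort~\cite{AD1,AD2} obtained global existence and found a logarithmic correction to the phase. Ifrim and Tataru~\cite{IT} gave another proof, building on~\cite{HIT}. The hypotheses were later weakened by Wang~\cite{Wa} and by Ai, Ifrim and Tataru~\cite{AIT}. For data without localization, quintic energy inequalities and extended lifespans are due to Berti, Feola and Pusateri~\cite{BFP}, Wu~\cite{Wu20}, and Deng, Ionescu and Pusateri~\cite{DIP}.

These global theorems are all stability results for water at rest. As recalled recently in~\cite{IPT}, the two dimensional global theory is confined to small localized data. Large solutions can develop singularities~\cite{CCFGG}. The natural question is thus whether those large solutions that do disperse are stable. Alinhac~\cite{Al} and Luk and Oh~\cite{LO} studied this question for quasilinear wave equations and for the Einstein equations. For the long-range Schr\"odinger equation, Cazenave and Naumkin~\cite{CN} treated large nonvanishing data with a strong quadratic phase.

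Progress on large profiles has come from the Schr\"odinger final-state problem. Kawamoto and Mizutani~\cite{KM} solved it for the defocusing cubic equation. Shen and Wu~\cite{SW} then covered both signs, by proving that the flow linearized at a large prescribed profile has an arbitrarily small growth exponent. We carry their idea over to the Cauchy problem for the quasilinear system~\eqref{ww}, and answer the stability question affirmatively.

For $t>0$, $x\ne0$ and $a:\R\to\mathbb C$, define
\begin{gather*}
k=k(t,x):=\operatorname{sgn}(x)\frac{t^2}{4x^2},\qquad \varphi:=-\frac{t^2}{4|x|},\\
A_t[a]:=t^{-1/2}e^{i\varphi}a(k),\qquad \nu[a](k):=\tfrac12|k|^{5/2}|a(k)|^2 .
\end{gather*}
Thus $\La'(k)=x/t$ and $\varphi_x=k$. A solution on $[t_0,\infty)$, $t_0\ge0$, with data in $\Sigma$ is said to \emph{scatter} if it is bounded in $H^{100}$ and, for large $t$,
\begin{equation}\label{scat}
\big\|U(t)-A_t\big[a_\infty e^{-i\nu[a_\infty]\log t}\big]\big\|_\infty\lsm t^{-1/2-c}
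\end{equation}
for some $c\in(0,1)$ and some $a_\infty\in C^{0,c}(\R)$ with $|a_\infty(k)|\lsm\min\{|k|^c,|k|^{-3}\}$. This is the form of the small-data asymptotics in \cite{AD1,IT}, but here all constants are arbitrary.

\begin{thm}[Stability of scattering solutions]\label{main}
There is an absolute constant $N$ with the following property. Let $U$ be any solution of~\eqref{ww} on $[t_0,\infty)$ that scatters. Then there is $\epsilon>0$ such that every $\widetilde U_0\in\Sigma$ with $\|\widetilde U_0-U(t_0)\|_{\Sigma_N}<\epsilon$ generates a solution on $[t_0,\infty)$ that scatters. The final amplitude $a_\infty\in L^\infty$ depends continuously on the data in the norm of $\Sigma_N$.
\end{thm}

The second theorem recognizes such solutions at a single time. Let
\[
B:=\frac{G(h)\psi+h_x\psi_x}{1+h_x^2},\qquad v:=\psi_x-Bh_x
\]
be the vertical and horizontal velocities at the surface, and set
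\[
\|\delta\|_U:=\|\delta-i\La(B\operatorname{Re}\delta)\|_{H^{-1/4}},\qquad
\|f\|_Z:=\big\|(|\xi|^{5/8}+|\xi|^4)\widehat f\,\big\|_\infty .
\]
The first norm measures Alinhac's good unknown. If $\|B\|_{W^{1,\infty}}\lsm1$, then $\|\delta\|_{H^{-1}}\lsm\|\delta\|_U\lsm\|\delta\|_{H^{1/4}}$.

\begin{thm}[A criterion at one time]\label{crit}
Let $0<\gamma<1/4$. There is $N=N(\gamma)$, and for every $K\ge1$ there is $T_0=T_0(\gamma,K)$, such that the following holds. Suppose that $T\ge T_0$, $U(T)\in\Sigma$ and
\begin{equation}\label{hyp}
\|U(T)\|_{H^N}+\|U(T)\|_Z+T^{1/2}\|U(T)\|_\infty+T^{-\gamma}\|SU(T)\|_U\le K .
\end{equation}
Then the solution exists on $[T,\infty)$ and scatters.

Conversely, a solution that scatters is bounded in every $H^n$ and satisfies $\|SU(t)\|_U\lsm_\eta t^\eta$ for every $\eta>0$. It obeys~\eqref{hyp} for all large $T$, with $K$ independent of $T$.
\end{thm}

Let $H$ be the Hilbert transform, so that $|D|=H\partial_x$, and put
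\begin{equation}\label{Q}
Q(U):=\tfrac12|D|(Hh)^2+i\La H(Hh\cdot|D|\psi).
\end{equation}

\begin{cor}[Open sets of large global solutions]\label{large}
Let $f\in\Sigma$ be arbitrary. For all large $T$, the datum
\[
U(T):=e^{-iT\La}f-Q(e^{-iT\La}f)
\]
and all data close to it in $\Sigma_N$ generate solutions on $[T,\infty)$ that scatter. As $T\to\infty$, the function $\nu[a_\infty]$ of $U$ converges uniformly to $2k^4|\widehat f(k)|^2$.
\end{cor}

\begin{remark}[What is large]
The number $\|\nu[a_\infty]\|_\infty$ is invariant under scaling and translations. It is small in the small-data theory and arbitrarily large in Corollary~\ref{large}. The waves in that corollary have small slope for $t\ge T$. Theorem~\ref{main} places no restriction on the slope at finite times.
\end{remark}

\begin{remark}[The exponent $1/4$]
An envelope soliton of height $T^{-1/2}$ and width $T^{1/2}$ formally satisfies~\eqref{hyp} with $\gamma=1/4$. This suggests that the range of $\gamma$ is the natural one. We do not prove that it is sharp. Note that $N$ does not depend on the size $K$.
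\end{remark}

\subsection{The main difficulty}
Decay is deduced from a bound on $(S-2)U$, which solves the linearized equation. This requires growth slower than $t^{1/4}$. If $U$ has pointwise size $Kt^{-1/2}$, the energy estimates of the small-data theory give growth $t^{CK^2}$. The loss has a physical source: a uniform wave train with the local amplitude of $A_t[a]$ is Benjamin--Feir unstable, with rate $\nu[a]/t$. Waiting longer does not reduce the exponent. In addition, the explicit normal form that exposes this instability loses derivatives.

\subsection{Our approach}
As in~\cite{SW}, we bound the linearized flow on intervals $[R,e^LR]$, with $L$ fixed and $R\to\infty$, and multiply the bounds.

\subsubsection{Frequencies below a small power of $R$}
After the normal form and an averaging in time, two terms survive. One is skew-adjoint. The other couples the sidebands of the local frequency $k$. We localize and freeze the coefficients, and reach a $2\times2$ system which oscillates at first and is then nilpotent to leading order. This localization and the use of nilpotency are taken from~\cite{SW}. For constant coefficients the nilpotent structure appears in the work of Banica and Vega~\cite{BV}.

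\subsubsection{High frequencies}
The first step leaves an error that gains a power of $R$ and loses twelve derivatives. To remove the loss we use the wave action, which is why $\|\cdot\|_U$ has regularity $-1/4$. A block diagonalization of the kind used in \cite{BD,BFP} shows that the action is conserved up to arbitrarily negative Sobolev norms. Iterating the first step makes these norms negligible.

\subsubsection{The nonlinear problem}
We use a $Z$ norm as in~\cite{IP} and test by wave packets as in~\cite{IT}. The Sobolev norms of $U$ itself are controlled by the energy inequality of~\cite{DIP}.

\section{Preliminaries}

\subsection{Notation}
The Fourier transform is unitary. We fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. It defines $P_{\le\lambda}=\chi(D/\lambda)$, $P_{>\lambda}=I-P_{\le\lambda}$ and the dyadic projections $P_\lambda$. We also fix $0\le\vartheta\in C_c^\infty(-1,1)$ with integral one, and put $\vartheta_w=w^{-1}\vartheta(\cdot/w)$. We write $z^+=z$ and $z^-=\bar z$. Operators and differentials are real-linear, and adjoints refer to $\operatorname{Re}\int f\bar g$. Symbols $b(x,D)$ are quantized on the left.

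We write~\eqref{ww} as $U_t+i\La U=\mc N(U)=\sum_{j\ge2}\mc N_j(U)$, with $\mc N_j$ homogeneous of degree $j$, and set $\mc L:=-i\La+D\mc N(U)$. By the shape derivative formula~\cite{La}, the equation $\delta_t=\mc L\delta$ for $\delta=\dot h+i\La\dot\psi$ reads
\begin{equation}\label{lin}
\dot h_t=G(h)(\dot\psi-B\dot h)-(v\dot h)_x,\qquad
\dot\psi_t=-\dot h-v\dot\psi_x+B\dot h_t+Bv\dot h_x .
\end{equation}

\subsection{Local theory and the energy inequality}

\begin{prop}[Local theory]\label{local}
A datum in $\Sigma$ at time $t_0$ generates a unique maximal solution $U\in C^1([t_0,t_*);H^\infty)$. If $t_*<\infty$, then $\|U(t)\|_{H^{10}}$ is unbounded. The function $\delta=(S-2)U$ belongs to $C^1([t_0,t_*);H^\infty)$ and solves $\delta_t=\mc L\delta$. If $T<t_*$ and $n\ge20$, then all data in $\Sigma$ sufficiently close in $\Sigma_{n+2}$ generate solutions on $[t_0,T]$, and $(U(T),x\partial_xU(T))\in H^n\times H^5$ depends continuously on them.
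\end{prop}

The unweighted statements are classical \cite{Wu97,La,ABZ,AD2}. The weighted ones follow in the usual way, by differentiating the scaling family at $\lambda=1$ and using the finite-time energy estimates for~\eqref{lin}.

Next let $U^\sharp:=h+i\La(\psi-T_Bh)$, where $T_B$ is the paraproduct. We use \cite[Theorem~1.1]{DIP}, which is uniform in the period and is applied there also on the line. Let $n\ge6$. Suppose that on $[t_1,t_2]$
\[
\|U^\sharp\|_{H^n}+\|U\|_{H^{n-1/2}}\le A,\qquad
\sum_\lambda\jb\lambda^4\big(\|P_\lambda U\|_\infty+\|P_\lambda U^\sharp\|_\infty\big)\le\epsilon(t)\ll1 ,
\]
with $\epsilon$ continuous. That theorem gives
\[
\|U^\sharp(t_2)\|_{H^n}^2\lsm\|U^\sharp(t_1)\|_{H^n}^2+A^2\int_{t_1}^{t_2}\epsilon(t)^3\,dt .
\]
Let $2\le p<\infty$ and let $\|U\|_{W^{10,p}}$ be small. Then $\|B\|_\infty\lsm\|U\|_{W^{10,p}}$, by the proof of Lemma~\ref{multi} below. Hence we may take $\epsilon=C\|U\|_{W^{10,p}}$, and $\|U\|_{H^{n-1/2}}\lsm\|U^\sharp\|_{H^n}\lsm\|U\|_{H^{n+1/2}}$. Choosing $A=C\sup\|U^\sharp\|_{H^n}$ and absorbing the integral, we get
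\begin{equation}\label{energy}
\sup_{[t_1,t_2]}\|U\|_{H^{n-1}}\lsm_n\|U(t_1)\|_{H^{n+1}}
\quad\text{if}\quad
\sup_{[t_1,t_2]}\|U\|_{W^{10,p}}+\int_{t_1}^{t_2}\|U\|_{W^{10,p}}^3\,dt\ll_{n,p}1 .
\end{equation}

\subsection{Useful lemmas}
We recall from~\cite{CS} that $G(h)=|D|+G_1+G_2+\cdots$, where
\begin{align*}
G_1\psi&=-|D|(h|D|\psi)-(h\psi_x)_x,\\
G_2\psi&=|D|\big(h|D|(h|D|\psi)\big)+\tfrac12|D|(h^2\psi_{xx})+\tfrac12(h^2|D|\psi)_{xx}.
\end{align*}
Let $q:=\frac12((|D|\psi)^2-\psi_x^2)$. The identity $H(fg-HfHg)=fHg+gHf$ gives $q=H(\psi_x|D|\psi)$ and $G_1\psi=|D|(\psi_xHh)-(Hh\,|D|\psi)_x$. Substitution in~\eqref{Q} yields
\begin{equation}\label{homol}
\mc N_2(U)+DQ(U)[-i\La U]+i\La Q(U)=0 .
\end{equation}
This is the quadratic part of the transformation in~\cite{CHSW}. Therefore $V:=U+Q(U)$ solves
\begin{equation}\label{V}
V_t+i\La V=\mc C(U)+\mc R(U),\qquad \mc R:=\mc N_{\ge4}+DQ[\mc N_{\ge3}],
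\end{equation}
where $\mc C:=\mc N_3+DQ[\mc N_2]=\mc C_h+i\La\mc C_\psi$ and
\begin{align*}
\mc C_h&=G_2\psi+|D|(Hh\cdot HG_1\psi),\\
\mc C_\psi&=|D|\psi\,(G_1\psi+h_x\psi_x)+H(HG_1\psi\cdot|D|\psi+Hh\cdot|D|q).
\end{align*}
In particular $\mc C(U)$ is a finite sum of terms
\begin{equation}\label{terms}
m_0(D)\big[m_1(D)U^{\iota_1}\cdot m_4(D)\big(m_2(D)U^{\iota_2}\cdot m_3(D)U^{\iota_3}\big)\big].
\end{equation}
The $m_j$ are homogeneous, with nonnegative degrees whose sum is $5/2$. The degree of $m_0$ is at least $1/2$, and $m_4$ is either constant or of degree one.

Write $\mc C(U)=\sum_{\iota\in\{\pm\}^3}\mf s_\iota(D_1,D_2,D_3)[U^{\iota_1},U^{\iota_2},U^{\iota_3}]$, with trilinear symbols invariant under permutations of the pairs $(\iota_j,\xi_j)$. Each term~\eqref{terms} has a purely imaginary symbol. Indeed, $\mc C_h$ is linear and $\mc C_\psi$ is quadratic in $\psi=\La^{-1}(U-\bar U)/2i$, and each term contains an even number of the operators $H$, $\partial_x$. For $U=e^{ix}$ one finds $G_1\psi=0$, $\mc C_h=\frac14\sin x$ and $\mc C_\psi=\frac34(\cos3x-\cos x)$. By scaling and reflection,
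\begin{equation}\label{stokes}
3\,\mf s_{++-}(k,k,-k)=-\tfrac i2|k|^{5/2}.
\end{equation}

\begin{lem}[Multilinear estimates]\label{multi}
Let $M\ge30$ be an integer, $2\le p<\infty$ and $Y:=W^{2M,p}$. Let $U,U'\in H^\infty$ be small in $Y$. Then $B$, $v$ and $\mc N(U)$ are convergent power series in $U\in Y$ with values in $W^{2M-4,p}$. For $|s|\le M+20$,
\begin{gather*}
\|D\mc N_j(U)\|_{H^{s+2}\to H^s}\le(C\|U\|_Y)^{j-1},\qquad
\|DQ(U)\|_{H^{s+2}\to H^s}\lsm\|U\|_Y,\\
\|D\mc C(U)-D\mc C(U')\|_{H^{s+3}\to H^s}\lsm(\|U\|_Y+\|U'\|_Y)\|U-U'\|_Y,\\
\|\mc C(U)-\mc C(U')\|_p\lsm(\|U\|_Y+\|U'\|_Y)^2\|U-U'\|_Y,\qquad
\|D\mc R(U)\|_{H^{s+4}\to H^s}\lsm\|U\|_Y^3 .
\end{gather*}
Moreover $G(h)-|D|$ maps $H^{-M-10}$ to $H^{M+10}$, with norm controlled by $\|h\|_{H^{4M}}$.
\end{lem}

\begin{proof}
Let $\tau(x,y)=(h(x)-h(y))/(x-y)$. Let $\mc K_1+i\mc K_2$ be the operator with kernel $\pi^{-1}\partial_x\log(1+i\tau)$, where $\mc K_1,\mc K_2$ are real. The Plemelj formula for the complex velocity says that $F=\psi_x-iG(h)\psi$ satisfies $F=-i(H+\mc K_1+i\mc K_2)F$. Its imaginary part is
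\begin{equation}\label{DN}
G(h)=(I-\mc K_2)^{-1}(H+\mc K_1)\partial_x .
\end{equation}
We have $\tau_x=(h'(x)-\tau)/(x-y)$. By Calder\'on's theorem~\cite{Ca}, the kernel $\tau^j/(x-y)$ defines an operator of norm $\lsm(C_r\|h'\|_\infty)^j$ on $L^r$, $1<r<\infty$. Polarization gives the multilinear version. Commuting with $\partial_x$ replaces one copy of $h$ by $h'$. So these operators have norm $\lsm(C\|U\|_Y)^j$ on $W^{2M-3,p}$ and, by duality and interpolation, on $H^s$ for $|s|\le2M-3$. The series in~\eqref{DN} therefore converges on these spaces.

This proves the first claim, since $\psi_x=\partial_x\La^{-1}\operatorname{Im}U$ and $W^{2M-3,p}$ is an algebra. The displayed bounds follow from~\eqref{lin}, \eqref{Q}, \eqref{terms} and the definition of $\mc R$, because multiplication by a function in $W^{l,\infty}$ is bounded on $H^s$ for $|s|\le l$.

Finally, every derivative of $\tau$ of positive order lies in $L^2(\R^2)$. For $|x-y|\le1$ use $\tau=\int_0^1h'(y+\theta(x-y))\,d\theta$, and for $|x-y|>1$ differentiate the quotient. Hence $\mc K_1,\mc K_2$ are smoothing, and so is $G(h)-|D|=(I-\mc K_2)^{-1}(\mc K_1+\mc K_2H)\partial_x$.
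\end{proof}

\begin{lem}[Linear asymptotics]\label{disp}
If $\widehat f$ is supported in $\lambda/2\le|\xi|\le2\lambda$, then for $t>0$
\[
\big\|e^{-it\La}f-A_t[2e^{i\pi/4}|k|^{3/4}\widehat f\,]\big\|_\infty
\lsm t^{-3/4}\lambda^{1/8}\big(\|\widehat f\|_2+\|\xi\partial_\xi\widehat f\|_2\big).
\]
\end{lem}

\begin{proof}
By scaling and reflection, let $\operatorname{supp}\widehat f\subset[\frac12,2]$. The case $t\le1$ follows from Sobolev embedding. If $t\ge1$ and $k\notin[\frac14,4]$, integrate by parts once. Otherwise write $\widehat f=\widetilde\chi(\xi)(\widehat f(k)+\int_k^\xi\widehat f\,')$, with $\widetilde\chi\in C_c^\infty(0,\infty)$ equal to one near $[\frac14,4]$. Stationary phase for the first term gives the stated profile, with error $O(t^{-3/2}|\widehat f(k)|)$. By Fubini and van der Corput's lemma, the second term contributes at most
\[
C\int|\widehat f\,'(\xi)|\min\{t^{-1/2},(t|\xi-k|)^{-1}\}\,d\xi\lsm t^{-3/4}\|\widehat f\,'\|_2 .\qedhere
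\]
\end{proof}

We also record the Sobolev inequality
\begin{equation}\label{sob}
|\xi_0||\widehat f(\xi_0)|^2\lsm\|\widehat f\|_{L^2(|\xi|\sim|\xi_0|)}\big\||\widehat f|+|\xi\partial_\xi\widehat f|\big\|_{L^2(|\xi|\sim|\xi_0|)} .
\end{equation}
It implies $\|f\|_Z\lsm\|f\|_{\Sigma_4}$. By Cauchy--Schwarz, $\|DQ(U)[U']\|_Z\lsm\|U\|_{H^7}\|U'\|_{H^7}$.

\subsection{A model system}
We shall twice use the following identity. If $X'=(\mc A+\mc O)X$ and $\mc J'=\mc O$, then
\begin{equation}\label{avg}
\big((I-\mc J)X\big)'=\mc A(I-\mc J)X+(\mc A\mc J-\mc J\mc A-\mc J\mc O)X .
\end{equation}
The next lemma is a variant, with a cutoff, of the Fuchsian estimate in~\cite{SW}.

\begin{lem}\label{ode}
Let $0\le\nu\le K$ and $r(t)=r_0/t$ with $r_0\ge0$. On an interval in $(0,\infty)$ let $m=\sigma e^{ir}$, where $0\le\sigma\le1$, $|t\sigma'|\le K$, and $\sigma=1$ wherever $r\le1$. Then solutions of
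\[
X'=-\frac{i\nu}t\begin{pmatrix}1&m\\-\bar m&-1\end{pmatrix}X
\]
satisfy $|X(t)|\lsm_{K,\eta}(t/t')^\eta|X(t')|$ for $t\ge t'$ and every $\eta>0$.
\end{lem}

\begin{proof}
Split $[t',t]$ into the parts where $r\ge r_*$, $1\le r\le r_*$ and $r\le1$, with $r_*=r_*(K)$ large. On the first, let $\mc A$ and $\mc O$ be the diagonal and off-diagonal parts of the matrix, and $\mc J=\int_{t'}^t\mc O$. Since $t^{-1}e^{ir}=(i/r)\partial_te^{ir}$, integration by parts gives $|\mc J|\lsm_K1/r$. The matrix $\mc A$ is skew-Hermitian. The last term of~\eqref{avg} is $O(|X|/(rt))$, and $\int dt/(rt)\le1/r_*$. So the flow is bounded there. The second part has bounded logarithmic length, and Gronwall's inequality applies. On the third part $m=1+O(r)$ and $\int r\,dt/t\le1$. The matrix with $m=1$ has square zero, so it has norm at most $\eta/K$ for a suitable norm on $\mathbb C^2$. Gronwall's inequality in that norm finishes the proof.
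\end{proof}

\section{The linearized equation}\label{seclin}

Fix $0<c\le1/8$ and $K\ge1$. We call a smooth solution $U$ a \emph{$(c,K,n)$-wave} on an interval if $\|U(t)\|_{H^n}\le K$ and there is a continuous function $a(t,k)$ with
\begin{equation}\label{wave}
\begin{gathered}
\|U(t)-A_t[a(t)]\|_\infty\le Kt^{-1/2-c},\qquad |a(t,k)|\le K\min\{|k|^c,|k|^{-3}\},\\
|a(t,k)-a(t,k')|\le Kt^{-c}\quad\text{for }|k-k'|\le t^{-1/2+c}.
\end{gathered}
\end{equation}
The wave is \emph{coherent} if also
\begin{equation}\label{coh}
\big\|a(t)-a(t')e^{-i\nu[a(t')]\log(t/t')}\big\|_\infty\le Kt^{-c}\qquad\text{for }t'\le t\le2t' .
\end{equation}
For amplitudes obeying the pointwise bound in~\eqref{wave}, we have $|\nu[a]-\nu[a']|\lsm_K|a-a'|$ and $\nu[a]\lsm_K\min\{|k|,|k|^{-1}\}$.

\subsection{Freezing the wave}\label{secfreeze}
Let $U$ be a $(c,K,n)$-wave on $I=[R,R']$, where $R'\le e^LR$. Unless we say otherwise, constants may depend on all parameters except $R$. The symbol $o(\cdot)$ refers to $R\to\infty$, uniformly in $U$. Put
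\[
\varepsilon:=c/C_0,\qquad\rho:=R^\varepsilon,\qquad c_0:=\varepsilon c/10,\qquad\ell_0:=R^{-1/2+c}.
\]
In $\rho^C$ the exponent $C$ is always absolute, and the absolute constant $C_0$ is so large that each such power is at most $R^{c/100}$. The parameters $M\ge30$ and $0<\kappa\le c_0/10$ are free for now. We set $\rho_1:=\rho^{c/(8M)}$ and $Y=W^{2M,p}$, and take first $p$ and then $n$ large in terms of $c,M,\kappa$ only.

For $t\in I$, the function $\alpha:=\chi(k/\rho)(1-\chi(\rho k))\,(\vartheta_{\ell_0}*a(t))$ satisfies
\begin{equation}\label{alpha}
\begin{gathered}
\operatorname{supp}\alpha\subset\{\rho^{-1}\le|k|\le2\rho\},\qquad|\alpha|\le2K\min\{|k|^c,|k|^{-3}\},\\
|\partial_k^l\alpha|\lsm_l(\rho^C/\ell_0)^l,\qquad\|U(t)-A_t[\alpha]\|_\infty\lsm R^{-1/2}\rho^{-c}.
\end{gathered}
\end{equation}
In each term~\eqref{terms}, multiply $m_0$, and also $m_4$ if it is not constant, by $1-\chi(\rho\,\cdot)$. Call the resulting cubic form $\mc C^\rho$ and its symmetrized symbols $\mf s^\rho_\iota$. They are still purely imaginary, and~\eqref{stokes} holds for them when $|k|\ge2/\rho$.

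\begin{lem}\label{freeze}
Let $\alpha$ satisfy~\eqref{alpha} at time $t$. Put $A:=A_t[\alpha]$, $A^\rho:=P_{>\rho^{-2}}P_{\le\rho_1}A$ and $\mc T:=D\mc C^\rho(A^\rho)P_{\le\rho}$. Then, for $|s|\le M$,
\begin{gather}
\|U\|_Y+\|U_t\|_Y\lsm R^{-1/2+\kappa},\qquad
\|D\mc C(U)-\mc T\|_{H^{s+4}\to H^s}\lsm R^{-1-c_0},\label{f1}\\
\mc C(U)=\chi(k/\rho_1)^3\sum_\iota\mf s^\rho_\iota(\iota_1k,\iota_2k,\iota_3k)A^{\iota_1}A^{\iota_2}A^{\iota_3}
+O_{L^p+L^\infty}(R^{-3/2-2c_0}).\label{f2}
\end{gather}
The operator $\jb D^s\mc T\jb D^{-s}$ has norm $O(\rho^C/R)$ on $L^2$. Up to an error of norm $O(\rho^CR^{-3/2})$, it equals
\begin{equation}\label{f3}
z\mapsto\frac1t\sum_{j\in\{0,\pm2\}}\sum_{\iota=\pm}e^{ij\varphi}\,b_{j,\iota}(k,D)z^\iota,
\end{equation}
where
\[
b_{j,\iota}(k,\xi'):=3\chi(k/\rho_1)^2\chi(\xi'/\rho)\frac{\jb{\xi'+jk}^s}{\jb{\xi'}^s}
\sum_{\iota_1+\iota_2=j}\alpha^{\iota_1}\alpha^{\iota_2}\,\mf s^\rho_{\iota_1\iota_2\iota}(\iota_1k,\iota_2k,\xi').
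\]
\end{lem}

\begin{proof}
Interpolation between $L^\infty$, $L^2$ and $H^n$ gives $\|U\|_{W^{l,p}}\lsm R^{-1/2+\kappa}$ for any prescribed $l$, once $p$ and $n$ are large. Lemma~\ref{multi}, with a larger $M$, then bounds $U_t$.

Near the support of $A$ we have $|\varphi_{xx}|\lsm\rho^C/R$ and $|\partial_x\alpha(k)|\lsm R^{-1/2}$. Taylor's formula gives
\begin{equation}\label{transl}
A(x-y)=e^{-iyk(t,x)}A(x)+O(\rho^CR^{-1}\jb y^2).
\end{equation}
For $|y|\ge R^{1/2}$ this is trivial. Since $\chi(\rho^2k)A=0$, it follows that $\|P_{\le\rho^{-2}}A\|_\infty\lsm\rho^C/R$. Also $\|A\|_2\lsm\rho^C$, so~\eqref{alpha} and interpolation give
\[
\|P_{\le\rho_1}(U-A)\|_Y\lsm\rho_1^{2M}\|U-A\|_p\lsm\rho^{c/4-c}R^{-1/2+\kappa}.
\]
Taking $l$ large, we have $\|P_{>\rho_1}U\|_Y\lsm\rho^{-1}R^{-1/2}$. Altogether $\|U-A^\rho\|_Y\lsm R^{-1/2}\rho^{-c/2}$.

We replace $U$ by $A^\rho$ using Lemma~\ref{multi}. The parts removed from $m_0$ and $m_4$ have norm $O(\rho^{-1/2})$ on $H^s$ and on $W^{l,p}$, and $P_{>\rho}:H^{s+4}\to H^{s+3}$ has norm $O(\rho^{-1})$. Since $\rho^{-c/2}=R^{-5c_0}$, this proves~\eqref{f1} and $\|\mc C(U)-\mc C^\rho(A^\rho)\|_p\lsm R^{-3/2-2c_0}$.

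Now include the cutoffs of $A^\rho$, the cutoff $P_{\le\rho}$ and the weight $\jb{\xi_1+\xi_2+\xi_3}^s\jb{\xi_3}^{-s}$ in the symbols. The weight and its derivatives are $O(\rho_1^M)=O(\rho)$ on the support. Each term of $\jb D^s\mc T\jb D^{-s}z$ takes the form
\[
\int F(y)A^{\iota_1}(x-y_1)A^{\iota_2}(x-y_2)\,(m(D)z^\iota)(x-y_3)\,dy,
\qquad \|m\|_\infty+\int\jb y^4|F|\,dy\lsm\rho^C .
\]
Here $m$ is the truncated homogeneous multiplier acting on $z^\iota$, and the remaining symbol is smooth and compactly supported. This gives the norm bound, and inserting~\eqref{transl} gives~\eqref{f3}. Inserting~\eqref{transl} in all three factors of $\mc C^\rho(A^\rho)$ gives~\eqref{f2}.
\end{proof}

\subsection{Estimates on logarithmic time intervals}

\begin{prop}\label{block}
There is $n=n(c)$, and for each $\eta>0$ there is $C_*=C_*(c,K,\eta)$, such that the following holds for every $L\ge1$ and all $R$ sufficiently large in terms of $c,K,\eta,L$. If $U$ is a coherent $(c,K,n)$-wave on $I=[R,R']\subset[R,e^LR]$, then every smooth solution of $\delta_t=\mc L\delta$ satisfies
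\[
\|\delta(t)\|_U\le C_*(t/R)^\eta\|\delta(R)\|_U,\qquad t\in I .
\]
\end{prop}

The point is that $C_*$ does not depend on $L$. The proof follows Lemmas~\ref{low} and~\ref{high}. Define $\alpha(R)$ as in Section~\ref{secfreeze}, and from now on put
\[
\alpha(t):=\alpha(R)e^{-i\nu\log(t/R)},\qquad\nu:=\nu[\alpha(R)].
\]
By~\eqref{coh}, the bounds~\eqref{alpha} hold for $\alpha(t)$ throughout $I$. Let $\mc T(t)$ be the corresponding operator.

\begin{lem}[Low-frequency estimate]\label{low}
For $|s|\le M$ and $R$ large, solutions of $z_t=(-i\La+\mc T)z$ satisfy
\[
\|z(t)\|_{H^s}\le C(K,\eta)(t/t')^\eta\|z(t')\|_{H^s},\qquad t'\le t\text{ in }I .
\]
\end{lem}

\begin{proof}
Let $g=e^{it\La}\jb D^sz$. Call an operator \emph{negligible} if its norm on $L^2$ is $o(1/R)$ on $I$. Such operators can be absorbed by Duhamel's formula. We may thus assume that $g$ evolves by~\eqref{f3}, conjugated by $e^{it\La}$. We use the scales
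\[
\mu:=R^{-1/2+c/10},\qquad\ell:=R^{-1/2+c/2},\qquad X:=R^{1/2+c/2},
\]
and the cutoff $\Pi:=\chi(x/X)$. The formula for $b_{j,\iota}$ gives
\begin{equation}\label{diag}
b_{0,+}(k,k)=-2i\beta(k)|\alpha|^2,\qquad b_{2,-}(k,-k)=-i\beta(k)\alpha^2 .
\end{equation}
Here $\beta$ is real, $|\beta|\lsm|k|^{5/2}$, and $\beta=\frac12|k|^{5/2}$ for $2/\rho\le|k|\le\rho_1$. The symbols $b_{0,\pm}(k(t,x),\xi')$ vanish for $|\xi'|\le1/\rho$ and are smooth. Each derivative in $\xi'$ costs $\rho^C$, and each derivative in $t$ or $x$ gains $R^{-1/2}$.

\emph{Step 1: the oscillating terms.}
The term $(j,\iota)=(0,-)$ is $t^{-1}e^{it\La}b_{0,-}(k,D)e^{it\La}$, applied to $\bar g$. By the symbolic calculus, it is the time derivative of
$(2it)^{-1}e^{it\La}b_{0,-}(k,D)\La^{-1}e^{it\La}$
up to $O(\rho^CR^{-3/2})$. Its integral over any subinterval of $I$ is therefore $O(\rho^CR^{-1/2})$.

For $j=\pm2$ we compute the kernel acting on $\widehat g(\xi')^\iota$ by stationary phase in $x/t$. The phase $j\varphi-x(\xi-\iota\xi')$ has a single critical point, given by $jk=\xi-\iota\xi'$. The critical value is $-jt\La(k)$, and $\varphi_{xx}=1/(t\La''(k))$. Each successive term in the expansion gains $\rho^C/(R\ell_0^2)\le R^{-c}$. Keeping enough terms, we find that the kernel equals
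\begin{equation}\label{kernel}
t^{-1/2}e^{it\Psi}\,\widetilde b(t,\xi,\xi'),\qquad
\Psi=\La(\xi)-\iota\La(\xi')-j\La(k),\qquad k=(\xi-\iota\xi')/j,
\end{equation}
up to a negligible operator. Here $|\widetilde b|+|t\partial_t\widetilde b|\lsm\rho^C$, and on the support $|\xi|,|\xi'|\lsm\rho$ and $|k|\ge1/\rho$. For $(j,\iota)=(2,-)$,
\begin{equation}\label{lead}
\widetilde b=\big(|\La''(k)|/4\pi\big)^{1/2}e^{-i\pi/4}\,b_{2,-}(k,-\xi')+O(R^{-c}).
\end{equation}
The integral of~\eqref{kernel} over a subinterval of $I$ is $O(\rho^CR^{-1/2}\min\{R,|\Psi|^{-1}\})$.

If $\iota=+$, then $|\La(\xi)-\La(\xi')|\le\La(2k)$, so $|\Psi|\ge(2-\sqrt2)\La(k)$. If $(j,\iota)=(-2,-)$, then $\Psi\ge2\La(k)$. In the remaining case $(2,-)$, write $\xi,\xi'=k(1\pm y)$, so that
\[
\Psi=\La(k)\big(\sqrt{|1+y|}+\sqrt{|1-y|}-2\big).
\]
The bracket has a double zero at $y=0$, simple zeros at $y=\pm5/4$, and no others. Hence
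\[
|\Psi|^{-1}\lsm\rho^C\big(|\xi-\xi'|^{-2}+|\xi+9\xi'|^{-1}+|9\xi+\xi'|^{-1}\big).
\]
Let $\mc B$ be the operator obtained by multiplying the $(2,-)$ kernel by $\chi((\xi-\xi')/\mu)$. Let $\mc D$ be the $(0,+)$ term, and let $\mc O$ be the sum of all that remains. Schur's test gives
\begin{equation}\label{O}
\Big\|\int_R^t\mc O\Big\|\lsm\rho^CR^{-1/2}(\mu^{-1}+\log R)\lsm\rho^CR^{-c/10}.
\end{equation}

\emph{Step 2: the sideband term.}
Schur's test applied to the kernel of $\mc B$ gives the bound $\rho^CR^{-1/2}\mu=\rho^CR^{-1+c/10}$. So any relative error $O(\rho^CR^{-2c/5})$ in this kernel is negligible. A derivative in $\xi$ or $\xi'$ costs $\rho^CR\mu$, and $R\mu/X=R^{-2c/5}$. Since $I-\Pi$ is $x/X$ times a bounded function, both $\mc B(I-\Pi)$ and $(I-\Pi)\mc B$ are negligible.

Choose a smooth partition $\sum_l\chi_l(\xi)^2=1$ at scale $\ell$, with bounded overlap and centers $\xi_l$. Write $\alpha_l,\beta_l,\nu_l,d_l$ for the values of $\alpha,\beta,\nu,|\La''|$ at $\xi_l$. On the $l$th cell, freeze $\widetilde b$ at $(\xi_l,\xi_l)$, replace $\Psi$ by $-d_l(\xi-\xi')^2/4$, and replace $\chi_l(\xi)$ by $\chi_l(\xi')$. The relative errors are $\rho^C$ times $\ell/\ell_0$, $R\mu^2\ell$ and $\mu/\ell$. All three are at most $R^{-2c/5}$. By~\eqref{diag} and~\eqref{lead}, the frozen kernel is
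\[
-\frac{i\beta_l}t\,(-i\alpha_l^2)\cdot\Big(\frac{td_l}{4\pi}\Big)^{1/2}e^{i\pi/4}e^{-itd_l(\xi-\xi')^2/4}\chi\Big(\frac{\xi-\xi'}\mu\Big).
\]
Convolution in $\xi$ with the part after the dot is a multiplication in $x$. Completing the square shows that the multiplier is $m_l+O((td_l\mu^2)^{-1})$, uniformly in $x$, where
\[
m_l(t,x):=e^{ix^2/(td_l)}\chi\Big(\frac{2x}{td_l\mu}\Big).
\]
Define $(\mc B_lg)(x):=-it^{-1}\beta_l(-i\alpha_l^2)m_l(t,x)\overline{g(-x)}$, with $\mc B_l=0$ if $\alpha_l=0$. The supports of the errors have bounded overlap, so
\begin{equation}\label{Bl}
\Big(\sum_l\|\chi_l(D)\mc Bg-\mc B_l\chi_l(D)g\|_2^2\Big)^{1/2}=o(1/R)\|g\|_2 .
\end{equation}
In particular $\|\mc B\|\lsm1/R$. The whole operator and $\mc D$ have norm $O(\rho^C/R)$, and hence so does $\mc O$. By~\eqref{avg} and~\eqref{O}, the substitution $g\mapsto(I-\int_R^t\mc O)g$ removes $\mc O$ up to negligible terms. It remains to study $g_t=(\mc D+\mc B)g$.

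\emph{Step 3: the skew-adjoint term.}
Since $b_{0,+}$ is imaginary, $\mc D+\mc D^*$ is negligible. Let $\mc D_0$ be the Fourier multiplier with symbol $-2it^{-1}\beta|\alpha|^2$. We have $k=\xi'$ exactly when $x/t=\La'(\xi')$. Therefore
\[
b_{0,+}(k,\xi')-b_{0,+}(\xi',\xi')=e(x/t,\xi')\big(x/t-\La'(\xi')\big),
\]
where $e$ vanishes for $|\xi'|\le1/\rho$, and its derivatives of order $l$ are $O((\rho^C/\ell_0)^{l+1})$. Since $R\ell_0^2\ge\rho^C$, the rescaled Calder\'on--Vaillancourt theorem gives
\[
\|e(x/t,D)\|\lsm\rho^C/\ell_0,\qquad\|(\partial_{\xi'}e)(x/t,D)\|\lsm\rho^C/\ell_0^2 .
\]
The operator with symbol $e\cdot(x/t-\La')$ is $e(x/t,D)(x/t-\La'(D))+it^{-1}(\partial_{\xi'}e)(x/t,D)$, and $(x/t-\La'(D))e^{-it\La}=e^{-it\La}x/t$. Hence
\[
\|(\mc D-\mc D_0)\Pi\|\lsm\frac{\rho^C}R\Big(\frac X{R\ell_0}+\frac1{R\ell_0^2}\Big)=o(1/R).
\]
Taking adjoints, $\Pi(\mc D-\mc D_0)$ is negligible. So is $[\Pi,\mc D_0]$, whose norm is $O(\rho^C/(RX\ell_0))$.

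\emph{Step 4: conclusion.}
Up to terms of size $o(1/R)\|g\|_2$, Steps 2 and 3 give
\[
\partial_t(I-\Pi)g=\mc D(I-\Pi)g,\qquad\partial_t\Pi g=(\mc D_0+\mc B)\Pi g .
\]
So $\|(I-\Pi)g\|_2$ changes by $o(1)\sup\|g\|_2$. By~\eqref{Bl}, the functions $g_l=\chi_l(D)\Pi g$ solve
\begin{equation}\label{frozen}
\partial_tg_l=-2it^{-1}\beta_l|\alpha_l|^2g_l+\mc B_lg_l
\end{equation}
with errors of size $o(1/R)\|g\|_2$ in $\ell^2_lL^2$. If $|\xi_l|\notin[2/\rho,\rho_1]$, then $\beta_l|\alpha_l|^2=o(1)$ and the flow of~\eqref{frozen} is $I+o(1)$. Otherwise $\beta_l|\alpha_l|^2=\nu_l\lsm K^2$ and $-i\alpha_l^2=|\alpha_l|^2e^{2i\theta}$ with $\theta'=-\nu_l/t$. Then $w=e^{-i\theta}g_l$ solves
\[
w_t(x)=-i\nu_lt^{-1}\big(w(x)+m_l(t,x)\overline{w(-x)}\big).
\]
For each $x$, Lemma~\ref{ode} applies to $(w(x),\overline{w(-x)})$ with $r=x^2/(td_l)$. Indeed $td_l\mu^2\ge4$, so the cutoff in $m_l$ equals one when $r\le1$. Thus the flow of~\eqref{frozen} has norm at most $C(K,\eta)(t/t')^\eta$. Duhamel's formula in $\ell^2_lL^2$ now yields
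\[
\|g(t)\|_2\le C(K,\eta)(t/t')^\eta\|g(t')\|_2+o(1)\sup_{[t',t]}\|g\|_2 .
\]
For large $R$ the last term is absorbed.
\end{proof}

\begin{lem}[High-frequency estimate]\label{high}
Given $M\ge30$, there is $n$ with the following property. Let $U$ be a smooth solution on $I=[R,R']$ with $\|U\|_{H^n}\le K$, and with $\|U\|_\infty$ small in terms of $M,K$. If $\delta$ is smooth and $\delta_t=\mc L\delta+F$, then
\[
\sup_I\|\delta\|_U\le C(M,K)\Big(\|\delta(R)\|_U+(1+|I|)^{1/2}\sup_I\|\delta\|_{H^{-M}}+\int_I\|F\|_{H^1}\,dt\Big).
\]
\end{lem}

\begin{proof}
By interpolation $U$ is small in $W^{n/2,4}$. By Lemma~\ref{multi} and the equation, any prescribed number of space-time derivatives of $B$ and $v$ are bounded, and $\mf g:=1+B_t+vB_x\ge1/2$. The construction below uses a number of derivatives depending only on $M$. This determines $n$.

Let $\mf d$ be a positive even smooth Fourier multiplier equal to $|\xi|$ for $|\xi|\ge1$. Put $\omega:=P_{>1}\dot\psi-B\dot h$. From~\eqref{lin},
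\begin{equation}\label{good}
\dot h_t=\mf d\omega-(v\dot h)_x+\cdots,\qquad\omega_t=-\mf g\dot h-v\omega_x+\cdots .
\end{equation}
The dots contain terms bounded in $H^1$ by $\|F\|_{H^1}$. Their other terms are $(G(h)-\mf d)\omega$, $G(h)P_{\le1}\dot\psi$, $-vP_{\le1}\dot\psi_x$, and $-P_{\le1}$ applied to the right side of the second equation in~\eqref{lin}. By Lemma~\ref{multi} and~\eqref{DN}, these are bounded in $H^{M+2}$ by $\|\delta\|_{H^{-M}}$.

Set $\mc W:=\mf d^{-1/4}\mf g^{1/4}$ and $u:=\mc W\dot h+i(\mc W^*)^{-1}\omega$. Then
\begin{equation}\label{equiv}
\|u\|_2\lsm\|\delta\|_U\lsm\|u\|_2+\|\delta\|_{H^{-M}},\qquad\|u\|_{H^{-M-1}}\lsm\|\delta\|_{H^{-M}} .
\end{equation}
The homogeneous system~\eqref{good} preserves the form $\int(\dot h_1\omega_2-\omega_1\dot h_2)$, and so does the change of variables. Thus it becomes $u_t=\mc Au$ with $i\mc A$ symmetric. Equivalently, the complex-linear part of $\mc A$ is skew-symmetric and the antilinear part is symmetric.

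Let $\mathrm{OP}^m$ be the class of operators $u\mapsto b_1(x,D)u+b_2(x,D)\bar u$ with $b_1,b_2\in S^m_{1,0}$, bounded together with their time derivatives. Put $\Gamma:=\mf g^{1/4}\mf d^{1/2}\mf g^{1/4}$. The symbolic calculus gives, with $j=0$,
\begin{equation}\label{Aj}
\mc A=-v\partial_x-i\Gamma+\mc A_0+\mc A_-,
\end{equation}
where $\mc A_0\in\mathrm{OP}^0$ is complex-linear and $\mc A_-\in\mathrm{OP}^{-j/2}$ is antilinear. Suppose that~\eqref{Aj} holds for some $j\ge0$, and define
\[
\mc Y:=-\tfrac i4(\Gamma^{-1}\mc A_-+\mc A_-\Gamma^{-1})\in\mathrm{OP}^{-(j+1)/2}.
\]
This operator is antilinear and symmetric, so $e^{\mc Y}$ is symplectic. By Beals' commutator criterion, $e^{\pm\mc Y}\in\mathrm{OP}^0$. The operators $v\partial_x$ and $\Gamma$ commute with conjugation. Hence, modulo $\mathrm{OP}^{-(j+1)/2}$, the generator for $e^{-\mc Y}u$ is
\[
e^{-\mc Y}\mc Ae^{\mc Y}-e^{-\mc Y}\partial_te^{\mc Y}\equiv\mc A+[\mc A,\mc Y]
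\equiv\mc A-i(\Gamma\mc Y+\mc Y\Gamma)\equiv\mc A-\mc A_- .
\]
It has the same symmetry as $\mc A$ and satisfies~\eqref{Aj} with $j+1$.

After $4(M+1)$ steps we obtain an unknown $u_*$ that still obeys~\eqref{equiv}. The antilinear part of its generator has order $-2(M+1)$, and the complex-linear part does not contribute to the energy. Therefore
\[
\partial_t\|u_*\|_2^2\lsm\|\delta\|_{H^{-M}}^2+\|u_*\|_2\|F\|_{H^1}.
\]
Integrating and using~\eqref{equiv} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{block}]
Take $J:=\lceil2/c_0\rceil$, $M:=12J+13$ and $\kappa:=c_0/10$. These depend only on $c$, and hence so do $p$ and $n$.

Let $\mc M:=I+DQ(U)$. Linearizing~\eqref{V} gives
\[
\mc M_t+\mc M\mc L=-i\La\mc M+D\mc C(U)+D\mc R(U).
\]
Split $\mc M=\mc M_0+\mc M_1$ with $\mc M_1:=DQ(U)P_{>R^{1/10}}$. By Lemma~\ref{multi}, $\mc M_0=I+o(1)$ on $H^s$ for $|s|\le M$. Thus $\mc L=\mc L_0+\mc E$, where
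\begin{align*}
\mc L_0&:=\mc M_0^{-1}\big((-i\La+\mc T)\mc M_0-\partial_t\mc M_0\big),\\
\mc M_0\mc E&=(D\mc C(U)-\mc T)+D\mc R(U)-\mc T(\mc M_0-I)-(\partial_t\mc M_1+\mc M_1\mc L+i\La\mc M_1).
\end{align*}
In the last bracket we spend eight derivatives to gain $R^{-8/10}$ from the cutoff. Lemma~\ref{multi} and~\eqref{f1} then give
\begin{equation}\label{E}
\|\mc E\|_{H^{s+12}\to H^s}\lsm R^{-1-c_0},\qquad|s|\le M .
\end{equation}
The flow $\mc U_0(t,t')$ of $\mc L_0$ is conjugate by $\mc M_0$ to that of Lemma~\ref{low}, and obeys a bound of the same form.

Normalize $\|\delta(R)\|_U=1$ and put $\varrho:=R^{c_0/24}$. Define
\[
\delta_0(t):=\mc U_0(t,R)P_{\le\varrho}\delta(R),\qquad
\delta_{j+1}(t):=\int_R^t\mc U_0(t,t')\mc E\delta_j(t')\,dt' .
\]
By~\eqref{E}, $\|\delta_j\|_{H^s}\lsm R^{-jc_0/2}\varrho^{s+1}$ when $s\ge-1$ and $s+12j\le M$. In particular $\|\delta_j\|_U=o(1)$ for $1\le j\le J$, and $\|\mc E\delta_J\|_{H^1}\lsm R^{-2}$. Since $\varrho^2\|B\|_{W^{1,\infty}}=o(1)$, we also have
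\[
\|P_{\le\varrho}\delta(R)\|_{H^{-1/4}}\le1+o(1),\qquad\|\delta_0\|_U=\|\delta_0\|_{H^{-1/4}}+o(1).
\]
So $\|\delta_0(t)\|_U\le C(K,\eta)(t/R)^\eta$.

The remainder $\widetilde\delta:=\delta-\sum_{j=0}^J\delta_j$ solves
\[
\widetilde\delta_t=\mc L\widetilde\delta+\mc E\delta_J,\qquad\widetilde\delta(R)=P_{>\varrho}\delta(R),\qquad\|\widetilde\delta(R)\|_U\le3 .
\]
Let $E_j:=\sup_I\|\widetilde\delta\|_{H^{-1-12j}}$. Duhamel's formula for $\mc U_0$ and~\eqref{E} give
\[
E_j\lsm R^{-jc_0/2}+R^{-1}+R^{-c_0}E_{j-1},\qquad1\le j\le J .
\]
Hence $E_J\lsm R^{-1}(1+E_0)\lsm R^{-1}(1+\sup_I\|\widetilde\delta\|_U)$. Lemma~\ref{high} now yields
\[
\sup_I\|\widetilde\delta\|_U\le3C(M,K)+o(1)\big(1+\sup_I\|\widetilde\delta\|_U\big).
\]
We absorb the last term and add the bounds for $\delta_0,\dots,\delta_J$.
\end{proof}

\subsection{An arbitrarily small growth exponent}

\begin{prop}\label{linmain}
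Let $n=n(c)$ be as in Proposition~\ref{block} and let $\eta>0$. If $U$ is a coherent $(c,K,n)$-wave on $[T,T']$, with $T$ large in terms of $c,K,\eta$, then smooth solutions of $\delta_t=\mc L\delta$ satisfy
\[
\|\delta(t)\|_U\lsm_{c,K,\eta}(t/T)^\eta\|\delta(T)\|_U,\qquad T\le t\le T' .
\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{block} with $\eta/2$, and choose $L$ with $C_*\le e^{\eta L/2}$. The interval $[T,t]$ is a union of at most $1+L^{-1}\log(t/T)$ intervals of logarithmic length at most $L$. The product of the bounds is at most $C_*(t/T)^\eta$.
\end{proof}

\section{The asymptotic profile}

From now on $U(t)\in\Sigma$, $\delta:=(S-2)U$ and $f:=e^{it\La}V$. The map $U\mapsto V$ commutes with scaling, so $(S-2)V=(I+DQ(U))\delta$. Since $S$ commutes with $e^{-it\La}$, equation~\eqref{V} gives
\[
2x\partial_xf=e^{it\La}\big((I+DQ(U))\delta+2V-t\,\mc C(U)-t\,\mc R(U)\big).
\]
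Let $0<\gamma<1/4$. Suppose that $\|U\|_{H^n}\lsm1$ with $n$ large in terms of $\gamma$, that $\|U\|_\infty\lsm t^{-1/2}$, and that $\|\delta\|_U\lsm t^\gamma$. Interpolation gives $\|U\|_Y\lsm t^{-1/2+\gamma/2}$. By Lemma~\ref{multi}, for large $t$,
\begin{equation}\label{weight}
\|\jb\xi^{-3}\xi\partial_\xi\widehat f(t)\|_2\lsm t^\gamma,\qquad\|f(t)\|_{H^{n-2}}\lsm1 .
\end{equation}

\begin{prop}\label{profile}
There are $n$ and $c_1>0$, depending only on $c$ and $\gamma$, with the following property. Let $U$ be a $(c,K,n)$-wave on $[R,R']\subset[R,2R]$ with $\|\delta\|_U\le Kt^\gamma$, and let $R$ be large in terms of $c,\gamma,K$. Then for $t\in[R,R']$ and $\xi\ne0$,
\[
(|\xi|^{5/8}+|\xi|^4)\Big|\widehat f(t,\xi)-\widehat f(R,\xi)\exp\Big(-i\int_R^t\nu[a(t')](\xi)\frac{dt'}{t'}\Big)\Big|\lsm_{c,\gamma,K}R^{-c_1}.
\]
\end{prop}

\begin{proof}
We use Section~\ref{secfreeze} at each fixed time, with $M=30$. Set
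\[
\varepsilon_2:=\tfrac1{100}\min\{c_0,\tfrac14-\gamma\},\quad\rho_2:=R^{\varepsilon_2},\quad
\kappa:=\tfrac1{20}\min\{\varepsilon_2,\gamma\},\quad c_1:=\varepsilon_2/8 .
\]
Fix $\xi$, and write $\lambda=|\xi|$, $\varpi=\lambda^{5/8}+\lambda^4$ and $\nu=\nu[a(t)](\xi)$. If $\lambda\ge\rho_2$ or $\lambda\le16R^{-2}$, then~\eqref{sob} and~\eqref{weight} give $\varpi|\widehat f(t,\xi)|\lsm R^{-1/8}$ for large $n$, which suffices.

In the remaining range $w:=\lambda^{3/4}R^{-1/2}\le\min\{1,\lambda/2\}$. Define
\[
\phi(t):=e^{-it\La}\mc F^{-1}[\vartheta_w(\cdot-\xi)],\qquad
\Gamma(t):=\int V\bar\phi\,dx=\int\widehat f(t,\xi')\vartheta_w(\xi'-\xi)\,d\xi' .
\]
By~\eqref{weight},
\[
\varpi|\Gamma(t)-\widehat f(t,\xi)|\lsm\varpi w^{1/2}\lambda^{-1}\jb\lambda^3R^\gamma\lsm\rho_2^7R^{\gamma-1/4}\le R^{-c_1}.
\]
It is therefore enough to prove that
\begin{equation}\label{Gamma}
\varpi|\Gamma'+i\nu\Gamma/t|\lsm R^{-1-c_1},\qquad\text{where }\Gamma'=\int(\mc C(U)+\mc R(U))\bar\phi\,dx .
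\end{equation}
Since $t|\La''(\xi)|w^2\lsm1$, the function $\phi$ is a wave packet:
\[
|\partial_x^l(e^{-ix\xi}\phi)|\lsm_{l,l'}w^l\jb{w(x-t\La'(\xi))}^{-l'} .
\]
We have $\|\mc R(U)\|_2\lsm R^{-3/2+3\kappa}$ and $\|\phi\|_2\lsm w^{-1/2}$. So $\mc R$ contributes $O(\rho_2^4R^{-5/4+3\kappa})$ to~\eqref{Gamma}.

Let $\lambda\le1/\rho_2$. In each term~\eqref{terms} move $m_0(D)$ onto $\phi$ and use H\"older's inequality. This gives
\[
\varpi\Big|\int\mc C(U)\bar\phi\Big|\lsm\varpi\lambda^{1/2}w^{-1}R^{-3/2+3\kappa}\lsm\lambda^{3/8}R^{-1+3\kappa}.
\]
Also $\varpi\nu|\Gamma|\lsm\varpi\lambda^{5/2}\|V\|_\infty w^{-1}\lsm\lambda^2$. Thus~\eqref{Gamma} holds.

Finally let $1/\rho_2\le\lambda\le\rho_2$, and insert~\eqref{f2}. Its error contributes $O(\rho_2^5R^{-1-2c_0})$. Up to $O(R^{-10})$ we may restrict smoothly to $|x-t\La'(\xi)|\lsm R^{1/2+c/2}$, where $|k-\xi|\le\ell_0$. A term with $j=\iota_1+\iota_2+\iota_3\ne1$ has phase $j\varphi-x\xi$, whose derivative has modulus $|jk-\xi|\ge1/\rho_2$. One integration by parts shows that it contributes $O(\rho^CR^{-3/2})$. By~\eqref{stokes} and~\eqref{wave}, the terms with $j=1$ add up to
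\[
-\tfrac i2|k|^{5/2}|A|^2A=-it^{-1}\big(\nu+O(\rho^CR^{-c})\big)A .
\]
Since $\|A-V\|_\infty\lsm R^{-1/2}\rho^{-c}$ and $\|\phi\|_1\lsm w^{-1}$, their pairing with $\phi$ is $-i\nu\Gamma/t+O(\rho_2R^{-1-10c_0})$. This proves~\eqref{Gamma}.
\end{proof}

\section{Proof of the main theorems}

\subsection{The criterion is sufficient}
Assume~\eqref{hyp}. Fix $\gamma'\in(\gamma,\frac14)$, and put $\varepsilon_0:=(\frac14-\gamma')/20$ and $c:=\varepsilon_0/8$. Let $c_1$ be given by Proposition~\ref{profile} for $(c,\gamma')$, and let $c_2:=\min\{c,c_1\}$. We take $N\ge102$ large in terms of these numbers. Note that $\|V(T)\|_Z\lsm K^2$.

Let $K_1$ be large in terms of $K$ and $N$, and then let $T$ be large. Consider the bounds
\begin{equation}\label{boot}
\|U\|_{H^{N-2}}\le K_1,\qquad\|V\|_Z\le K_1,\qquad\|U\|_\infty\le3K_1t^{-1/2},\qquad\|\delta\|_U\le t^{\gamma'} .
\end{equation}
They hold strictly at $t=T$. We assume them on $[T,T']$ and improve each one. Estimate~\eqref{weight} holds on this interval with exponent $\gamma'$.

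\emph{The Sobolev norm.} Interpolation gives $\|U\|_{W^{10,100}}\lsm_{K_1}t^{-2/5}$. For large $T$, \eqref{energy} yields $\|U\|_{H^{N-2}}\le C_NK<K_1$.

\emph{The decay.} Define
\[
a(t,k):=2e^{i\pi/4}|k|^{3/4}\widehat f(t,k),\qquad\text{so that}\quad|a|\le2K_1\min\{|k|^{1/8},|k|^{-3}\}.
\]
Apply Lemma~\ref{disp} to $P_\lambda f$ for $\lambda\le t^{\varepsilon_0}$. The errors sum to $O(t^{-3/4+\gamma'+4\varepsilon_0})$. The higher frequencies contribute $O(t^{-1})$ to $V$, since $N$ is large, and $O(t^{-1/2-3\varepsilon_0})$ to $A_t[a]$. Also $\|Q(U)\|_\infty\lsm t^{-4/5}$. Hence
\[
\|U-A_t[a(t)]\|_\infty\lsm t^{-1/2-c},\qquad\|U\|_\infty\le(2K_1+1)t^{-1/2}.
\]
Let $|k-k'|\le t^{-1/2+c}$. If $t^{-\varepsilon_0}\le|k|\le t^{\varepsilon_0}$, then~\eqref{weight} gives
\[
|a(t,k)-a(t,k')|\lsm t^{\gamma'+4\varepsilon_0}|k-k'|^{1/2}\le t^{-c}.
\]
Otherwise both values are $O(t^{-c})$. So $U$ is a $(c,K_2,N-2)$-wave, with $K_2=K_2(\gamma,K_1)$.

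\emph{The $Z$ norm.} Summing Proposition~\ref{profile} over dyadic intervals gives $\|V(t)\|_Z\le\|V(T)\|_Z+O(T^{-c_1})<K_1$.

\emph{The vector field.} The same proposition shows that $|a|$, and hence $\nu[a]$, varies by $O(R^{-c_1})$ on $[R,2R]$. Thus~\eqref{coh} holds with exponent $c_2$. Proposition~\ref{linmain} with $\eta=\gamma$ gives
\[
\|\delta(t)\|_U\lsm(t/T)^\gamma\|\delta(T)\|_U\lsm t^\gamma ,
\]
with constants independent of $T$ and $T'$. This improves the last bound in~\eqref{boot} for large $T$.

By continuity and Proposition~\ref{local}, the solution exists on $[T,\infty)$ and satisfies~\eqref{boot} there. By~\eqref{coh}, $\nu[a(t)]$ converges uniformly to a limit $\nu_\infty$ at the rate $t^{-c_2}$. Using~\eqref{coh} again, $a(t)e^{i\nu_\infty\log t}$ converges at the same rate to a function $a_\infty$, and $\nu_\infty=\nu[a_\infty]$. This gives~\eqref{scat}, and also
\begin{equation}\label{limit}
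\big\|a_\infty-a(t)e^{i\nu[a(t)]\log t}\big\|_\infty\lsm_{\gamma,K}t^{-c_2}\log t,\qquad t\ge T .
\end{equation}
By~\eqref{limit} and~\eqref{wave}, we have $|a_\infty(k)-a_\infty(k')|\lsm t^{-c_2}\log t$ whenever $t\ge T$ and $|k-k'|\le t^{-1/2}$. So $a_\infty\in C^{0,c_2}$. It inherits the pointwise bound of $a$. Hence $U$ scatters.

\subsection{The criterion is necessary}
Let $U$ scatter, with exponent $c$ in~\eqref{scat}. Then $\|U\|_\infty\lsm t^{-1/2}$, and interpolation with $H^{100}$ gives $\|U\|_{W^{10,100}}\lsm t^{-2/5}$. By~\eqref{energy}, $U$ is bounded in every $H^n$.

The function $a(t):=a_\infty e^{-i\nu[a_\infty]\log t}$ satisfies~\eqref{coh} exactly, and its $C^{0,c}$ norm is $O(\log t)$. So for each $n$ there is $K$ such that $U$ is a coherent $(c/8,K,n)$-wave at large times. Proposition~\ref{linmain} gives $\|\delta(t)\|_U\lsm_\eta t^\eta$ for every $\eta>0$. Proposition~\ref{profile}, summed over dyadic intervals, then shows that $\|V(t)\|_Z$ is bounded. So is $\|U(t)\|_Z$. Thus~\eqref{hyp} holds for all large $T$ with a fixed $K$. This completes the proof of Theorem~\ref{crit}.\qed

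\subsection{Stability and large solutions}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\gamma=1/8$ and $N:=N(1/8)+2$. The solution $U$ satisfies~\eqref{hyp} for all large $T$ with some fixed $K$. Choose such a $T$ with $T\ge T_0(1/8,2K)$. By Proposition~\ref{local} and~\eqref{sob}, all data close to $U(t_0)$ in $\Sigma_N$ generate solutions on $[t_0,T]$ that satisfy~\eqref{hyp} with $2K$. By Theorem~\ref{crit}, they are global and scatter. For each fixed $t$, the function $a(t)e^{i\nu[a(t)]\log t}\in L^\infty$ depends continuously on the data. The convergence in~\eqref{limit} is uniform over the neighborhood, so $a_\infty$ is continuous as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{large}]
Put $u(t):=e^{-it\La}f$ and $U_1(t):=u-Q(u)$, where $f$ is now the given function. Lemma~\ref{disp} and~\eqref{sob} give $\|u\|_\infty\lsm t^{-1/2}$. Hence $\|u\|_{W^{l,p}}\lsm t^{-1/2+1/20}$ for every $l$, with $p$ large. Thus $U_1(T)\in\Sigma$, and the first three terms in~\eqref{hyp} are bounded uniformly in $T$. Since $Su=2e^{-it\La}x\partial_xf$, the function $SU_1$ is bounded in $H^1$.

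By~\eqref{homol}, $(\partial_t+i\La)U_1=\mc N_2(u)$. The solution with $U(T)=U_1(T)$ therefore satisfies, at time $T$,
\[
SU-SU_1=T\big(\mc N(U_1)-\mc N_2(u)\big).
\]
The bracket is at least cubic in $u$, so Lemma~\ref{multi} bounds the right side by $O(T^{1/10})$ in $H^1$. Hence~\eqref{hyp} holds with $\gamma=1/8$ and $K$ independent of $T$. Theorems~\ref{crit} and~\ref{main} give the first claim.

Finally, $\|V(T)-u(T)\|_Z=\|Q(U_1)-Q(u)\|_Z\lsm\|Q(u)\|_{H^7}\to0$. So $\nu[a(T)]\to2k^4|\widehat f(k)|^2$ uniformly, and~\eqref{limit} at $t=T$ gives the second claim.
\end{proof}

\end{document}
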